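\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newcommand{\Proof}{\noindent\textbf{\underline{Proof}.}\ }
\newcommand{\Proofof}[1]{\noindent\textbf{\underline{Proof} [of #1].}\ }
\newcommand{\fin}{\hspace*{\fill}$\blacksquare$\medskip}

\title[Irregular eigenvalue asymptotics]
{Irregular eigenvalue asymptotics for non-self-adjoint elliptic operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

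\begin{document}

\begin{abstract}
Let $N(r)$ count the eigenvalues of modulus at most $r$ of an elliptic
operator of order $m$ on a closed manifold of dimension $n$. In 1989
Agranovich and Markus bounded $N(r)/r^{n/m}$ from above and below for a large
class of operators with complex principal symbol. Their work left open whether
this ratio has a limit. We show that it need not. On every closed analytic
Riemannian manifold there are scalar counterexamples with real analytic
coefficients, arbitrarily close to the Laplacian. Under an explicit condition
on the principal symbol, the limit fails to exist for a generic real potential.
We also give counterexamples for Dirichlet problems, and elliptic operators for
which the lower limit is zero and the upper limit is positive.
\end{abstract}

\maketitle

\section{Introduction} \label{s1}

Let $M$ be a closed connected real analytic Riemannian manifold of dimension
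$n\geq1$. Let $A$ be a scalar elliptic differential operator on $M$ of order
$m\geq2$, with real analytic complex-valued coefficients and principal symbol
$p$. If $V$ is smooth and $A+V$ is invertible, then the spectrum of $A+V$ is
discrete. We write $N_V(r)$ for the number of eigenvalues of modulus at most
$r$, counted with algebraic multiplicity. Put $\nu:=n/m$,
\[
 l_-(V):=\liminf_{r\to\infty}\frac{N_V(r)}{r^\nu},\qquad
 l_+(V):=\limsup_{r\to\infty}\frac{N_V(r)}{r^\nu},
\]
and
\[
 c(p):=(2\pi)^{-n}\operatorname{vol}\{(x,\xi)\in T^*M\,:\,|p(x,\xi)|\leq1\}.
\]
When $p>0$, Weyl's law $l_-=l_+=c(p)$ holds for all lower order terms. This
goes back to T.~Carleman and M.V.~Keldysh, see \cite[chapter V]{GK}.

For complex $p$ Weyl's law can fail, and R.~Seeley \cite{Se86} gave an elliptic
operator with empty spectrum. In \cite{AM}, M.S.~Agranovich and A.S.~Markus
studied operators whose principal symbol omits a ray. They proved that
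$0<l_-\leq l_+<\infty$ whenever
\[
 d:=\frac1{n(2\pi)^n}\int_{S^*M}p^{-\nu}\neq0,
\]
and that $|d|\leq l_+$ and $l_-\leq c(p)$; see also \cite{Ag}. These results
determine the order of growth of the counting function. They leave open the
question of regular asymptotics: \emph{is $l_-$ always equal to $l_+$?}

Later work produced many operators for which the limit exists. Following
M.~Hager and J.~Sj\"ostrand \cite{HS,Sj}, W.~Bordeaux Montrieux \cite{BM} and
Bordeaux Montrieux and Sj\"ostrand \cite{BS} showed that suitable random lower
order terms restore Weyl's law almost surely. On the other hand, operators with
analytic coefficients can have a limit smaller than $c(p)$. We know of no
earlier example with $l_-<l_+$.

Here we answer the question in the negative. As in \cite{Sj,BS}, we assume a
symmetry under transposition. Throughout the paper there is a smooth, nowhere
vanishing, complex function $w$ such that
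\begin{equation} \label{sym}
 \int_M(Au)\,v\,w\,dx=\int_Mu\,(Av)\,w\,dx,\qquad u,v\in C^\infty(M).
\end{equation}
For a real vector field $Y$ on $M$, let $H_Y$ be its lift to $T^*M$, that is,
the Hamilton field of $\xi(Y(x))$. Our second hypothesis is that
\begin{equation} \label{star}
 I(Y):=\int_{T^*M}|p|e^{-|p|}\,\im\frac{H_Yp}{p}\,dx\,d\xi\neq0
 \qquad\text{for some }Y.
\end{equation}

The basic example is $A=-f\Delta$, with $f$ analytic and nowhere zero. Then
\eqref{sym} holds with $w=1/f$, and $\im(H_Yp/p)=\im(Yf/f)$. Taking
$Y=\im(\nabla f/f)$, we see that \eqref{star} holds exactly when $f/|f|$ is not
constant. More generally, let $A$ satisfy \eqref{sym} and let $\phi$ be real,
analytic and non-constant. Then $e^{is\phi}A$ satisfies both hypotheses for
every real $s$ with at most one exception, because $I(\nabla\phi)$ is a
non-constant affine function of $s$.

Let $(e_j)$ be a real orthonormal basis of $L^2(M)$ with
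$-\Delta e_j=\mu_j^2e_j$, $\mu_j\geq0$. Let $\EE(\mu)$ be the complex span of
the $e_j$ with $\mu_j\leq\mu$, and let $\EE$ be the set of all real finite
combinations of the $e_j$. We work with the averaged counting function
\[
 J_V(r):=\nu\int_0^r\frac{N_V(t)}{t}\,dt
 =\nu\sum_j\log^+\frac{r}{|\lambda_j|},
\]
where the $\lambda_j$ are the eigenvalues of $A+V$. It satisfies
\begin{equation} \label{NJ}
 l_-(V)\leq\liminf_{r\to\infty}\frac{J_V(r)}{r^\nu}
 \leq\limsup_{r\to\infty}\frac{J_V(r)}{r^\nu}\leq l_+(V).
\end{equation}
Potentials in $\EE$ produce too few eigenvalues, by a margin that does not
depend on the potential. Define
\[
 c_*(A):=\sup\Big\{\limsup_{r\to\infty}r^{-\nu}J_V(r)\,:\,
 V\in\EE,\ A+V\text{ invertible}\Big\}.
\]

\begin{proposition} \label{p1}
If \eqref{star} holds, then $c_*(A)<c(p)$.
\end{proposition}

We prove this in section~\ref{s2} by deforming $M$ into the complex domain. The
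technique is that of Aguilar and Combes \cite{AC}. Its use for improving upper
bounds on determinants is due to Melin and Sj\"ostrand \cite{MS}.

The main results are theorem~\ref{main} and corollary~\ref{cor} in
section~\ref{s4}. For a residual set of smooth real potentials,
\[
 l_-(V)\leq c_*(A)\qquad\text{and}\qquad l_+(V)\geq c(p).
\]
Under \eqref{star} this gives $l_-<l_+$, and the strict inequality persists for
generic potentials in suitable spaces of real analytic functions.
Theorem~\ref{dir} treats a Dirichlet problem.

The lower bound comes from section~\ref{s3}. There we show that a real
perturbation of size $\exp(-\delta r^{1/m})$ raises $r^{-\nu}J_V(r)$ to within
$O(\delta)$ of $c(p)$. Reducing to a finite determinant and lifting its small
singular values by a potential is the strategy of \cite{Sj}. We replace the
iteration used there by one penalized minimization, in the spirit of Ekeland's
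principle \cite{Ek}. The exponential smallness is what gives access to analytic
potentials. Category arguments and plurisubharmonic functions were combined
earlier by Christiansen and Hislop \cite{CH} to count resonances.
Section~\ref{s5} contains explicit examples on the torus.

\section{The complex deformation method} \label{s2}

Let $B$ be an invertible elliptic differential operator of order $m$ with smooth
coefficients and principal symbol $b$. Let $s_j$ be the eigenvalues of
$|B|=(B^*B)^{1/2}$. H\"ormander's theorem \cite{Ho68}, applied to $B^*B$, gives
\begin{equation} \label{weyl}
 \#\{j:s_j\leq r\}=c(b)r^\nu+O(r^{\nu-1/m}).
\end{equation}
Let $\lambda_j$ be the eigenvalues of $B$. Weyl's inequality
\cite[chapter II]{GK} for the compact operator $B^{-1}$ yields
\begin{equation} \label{upper}
 \nu\sum_j\log^+\frac r{|\lambda_j|}\leq\nu\sum_j\log^+\frac r{s_j}
 =c(b)r^\nu+o(r^\nu).
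\end{equation}
The left side is unchanged by a holomorphic deformation through similar
operators, whereas $c(b)$ may decrease.

\begin{lemma} \label{deform}
Let $\mathcal O\subset\C$ be a connected open neighbourhood of $0$. Let $B_t$,
$t\in\mathcal O$, be elliptic operators of order $m$ with principal symbols
$b_t$, whose coefficients are smooth and depend holomorphically on $t$. Suppose
that $B_0=A+V$ is invertible and that $B_t$ is similar to $B_0$ for small real
$t$. Then
\[
 \limsup_{r\to\infty}r^{-\nu}J_V(r)\leq\inf_{t\in\mathcal O}c(b_t).
\]
\end{lemma}

\Proof The operators $B_t:H^m\to L^2$ form a holomorphic Fredholm family. Hence
they are invertible outside a discrete set $\mathcal Z\subset\mathcal O$. For
every integer $k>\nu$, the function $\Tr B_t^{-k}$ is holomorphic on the
connected set $\mathcal O\setminus\mathcal Z$. It is constant for small real
$t$, so it is constant. These traces determine the regularized determinant
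$\det_k(1-\lambda B_t^{-1})$, whose zeros are the eigenvalues of $B_t$. Thus
$B_t$ and $B_0$ have the same eigenvalues and multiplicities for
$t\notin\mathcal Z$. Now apply \eqref{upper} to $B_t$ and use the continuity of
$t\mapsto c(b_t)$. \fin

\Proofof{proposition~\ref{p1}} Analytic vector fields are dense in the $C^1$
topology, so we may take $Y$ analytic in \eqref{star}. Let $\kappa_t$ be its
flow. For $V\in\EE$ and real $t$ put
\[
 B_tu:=\big((A+V)(u\circ\kappa_{-t})\big)\circ\kappa_t.
\]
This operator is similar to $A+V$, and its principal symbol is
$b_t=p\circ\exp(tH_Y)$.

All the $e_j$ extend holomorphically to one fixed complex neighbourhood of $M$.
This follows from the interior analytic estimates \cite{MN}, applied to the
harmonic functions $e^{\mu_js}e_j(x)$ on $M\times\R$. Hence there is $t_0>0$,
independent of $V\in\EE$, such that $B_t$ extends to a holomorphic family of
elliptic operators for $|t|<t_0$.

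By homogeneity, $c(b)=(2\pi)^{-n}\Gamma(\nu+1)^{-1}\int e^{-|b|}\,dx\,d\xi$. For
real $\eps$ we have
\[
 |b_{i\eps}|=|p|\Big(1-\eps\im\frac{H_Yp}p+O(\eps^2)\Big).
\]
So the derivative of $c(b_{i\eps})$ at $\eps=0$ is a positive multiple of
$I(Y)$. Choose $|\eps|<t_0$ with $c(b_{i\eps})<c(p)$. This choice does not
involve $V$, and lemma~\ref{deform} gives $c_*(A)\leq c(b_{i\eps})$. \fin

\section{Finite sections and exponentially small potentials} \label{s3}

Condition \eqref{star} is not needed in this section. We fix
\begin{itemize}
\item[i)] a real $V_0\in C^\infty(M)$ such that $B:=A+V_0$ is invertible,
\item[ii)] a number $\delta>0$.
\end{itemize}
We write $r=h^{-m}$, so that $r^\nu=h^{-n}$. Norms without a subscript are $L^2$
norms or operator norms.

\begin{theorem} \label{lift}
There are constants $C_0,C_1>0$, independent of $V_0$ and $\delta$, with the
following property. For all sufficiently small $h$ there is a real
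$W\in\EE(C_0/h)$ such that $\|W\|\leq3e^{-\delta/h}$, $B+W$ is invertible and
\[
 J_{V_0+W}(r)\geq\big(c(p)-C_1\delta\big)r^\nu.
\]
\end{theorem}

Below, the constants $C$ are independent of $V_0$, $\delta$ and $h$. All
estimates are asserted for $h\leq h_0(V_0,\delta)$. The remainders $o(\cdot)$
and $O(h^\infty)$ may depend on $V_0$ and $\delta$. We denote by $\av{g}$ the
mean of $g(\zeta)$ over the circle $|\zeta|=1$.

Let $B=U|B|$ be the polar decomposition and put $D:=|B|/r$. We call the
eigenvalues of $D$ $d_j$. By \cite{Se67}, the real powers of $|B|$ and the
unitary operator $U$ are classical pseudodifferential operators. Their principal
symbols are scalar and depend only on $p$. Hence $[\,|B|,U]$ and
$|B|^{1/2}[\,|B|^{1/2},U^*]$ have order $m-1$. Each can be written as
$T_0|B|^{1-1/m}+T_1$, where $\|T_0\|\leq C$ and $T_1$ is smoothing. As $m\geq2$,
it follows that
\begin{equation} \label{comm}
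 \|[D,U]u\|+\|D^{1/2}[D^{1/2},U^*]u\|\leq Ch\|(1+D)u\|.
\end{equation}
For $|\zeta|=1$ the operator $1-\zeta U^*$ has non-negative real part. Commuting
it with $D^{1/2}$, we obtain
\begin{equation} \label{garding}
 \re\big(Du,(1-\zeta U^*)u\big)\geq-Ch\|(1+D)u\|\,\|u\|.
\end{equation}

We now pass to a finite matrix. Let
\[
 \Pi:=1_{[0,4]}(D),\qquad\LL:=\operatorname{Ran}\Pi,\qquad K:=4rU\Pi.
\]
By \eqref{weyl}, $\dim\LL\leq Ch^{-n}$. Let $W$ be a smooth complex function with
$\|W\|_\infty\leq1$, and let $|\zeta|\leq1$. Since $D+4\Pi\geq4$, the operator
\[
 B+W+K-r\zeta=rU\big(D+4\Pi-\zeta U^*+r^{-1}U^*W\big)
\]
has an inverse $\tilde R$ with $\|\tilde R\|\leq1/r$. Define
\[
 S(W,\zeta):=(1-4r\Pi\tilde RU)|\LL.
\]
This matrix is holomorphic in $(W,\zeta)$, and
\begin{equation} \label{basic}
\begin{gathered}
 \|S(W,\zeta)\|\leq5,\qquad\|S(W,\zeta)-S(0,\zeta)\|\leq\|W\|_\infty,\\
 S(0,0)=D(D+4)^{-1}|\LL.
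\end{gathered}
\end{equation}
We have $\det S=\det(1-K\tilde R)$ and $1-K\tilde R=(B+W-r\zeta)\tilde R$. By the
Weinstein--Aronszajn formula \cite[section IV.6]{Ka}, the zeros of
$\det S(W,\cdot)$ in the closed unit disc are the eigenvalues of $(B+W)/r$, with
their multiplicities. If $B+W$ is invertible, Jensen's formula gives
\begin{equation} \label{jensen}
 \nu^{-1}J_{V_0+W}(r)=\av{\log|\det S(W,\cdot)|}-\log|\det S(W,0)|.
\end{equation}

Let $\sigma_j(\zeta)$ be the singular values of $S(0,\zeta)$. For $\tau>0$ put
\[
 \NN(\tau,\zeta):=\#\{j:\sigma_j(\zeta)\leq\tau\},\qquad
 L(\tau,\zeta):=\sum_j\log\max\{\sigma_j(\zeta),\tau\}.
\]
On average over the circle, few singular values are small.

\begin{lemma} \label{count}
For all $\tau\geq\sqrt h$, $\av{\NN(\tau,\cdot)}\leq C\tau^2h^{-n}$.
\end{lemma}

\Proof We may assume $\tau\leq1/2$. Fix $|\zeta|=1$ and put $Z:=\zeta U^*$. There
is a subspace of $\LL$ of dimension $\NN(\tau,\zeta)$ on which
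$\|S(0,\zeta)v\|\leq\tau\|v\|$. For $v$ in this subspace let
$u:=4(D+4\Pi-Z)^{-1}v$. Then
\[
 \Pi u=v-S(0,\zeta)v,\qquad(D-Z)u=4S(0,\zeta)v.
\]
Hence $\|u\|\geq\|v\|/2$, $\|(D-Z)u\|\leq8\tau\|u\|$ and
$\|(1+D)u\|\leq6\|u\|$. Since $Z$ is unitary,
\[
 \|(D-Z)u\|^2=\|(D-1)u\|^2+2\re\big(Du,(1-Z)u\big).
\]
By \eqref{garding} and $h\leq\tau^2$, this gives $\|(D-1)u\|\leq C\tau\|u\|$. The
triangle inequality then gives $\|(1-Z)u\|\leq C\tau\|u\|$.

Let $E_1$ and $E_2$ be the spectral projections of $D$ and $Z$ for the disc of
radius $4C\tau$ about $1$. Then $\|(1-E_i)u\|\leq\|u\|/4$ for $i=1,2$. So
$\|E_2E_1u\|\geq\|u\|/2$ on a space of dimension $\NN(\tau,\zeta)$, and
\[
 \NN(\tau,\zeta)\leq4\|E_2E_1\|_{\rm HS}^2=4\Tr(E_1E_2E_1).
\]
The projection $E_1$ does not depend on $\zeta$, and $\Tr E_1\leq C\tau h^{-n}$
by \eqref{weyl}. By the spectral theorem for $U$, the mean $\av{E_2}$ is a
scalar operator of size at most $C\tau$. The lemma follows. \fin

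Once the small singular values are cut off, the determinant is as large as
\eqref{upper} allows.

\begin{lemma} \label{szego}
We have
\[
 \big\langle L(\sqrt h,\cdot)\big\rangle-\log\det S(0,0)
 \geq\nu^{-1}c(p)h^{-n}-o(h^{-n}).
\]
\end{lemma}

\Proof We claim that, for every continuous $\varphi$ on $[0,25]$,
\begin{equation} \label{trace}
 \Big\langle\sum_j\varphi(\sigma_j^2)\Big\rangle
 =\sum_{d_j\leq4}\Big\langle\varphi\Big(\Big|\frac{d_j-\zeta}{d_j+4-\zeta}
 \Big|^2\Big)\Big\rangle+o(h^{-n}).
\end{equation}
As $\dim\LL\leq Ch^{-n}$, it suffices to treat polynomials $\varphi$. Put
$Q:=(D+4\Pi)^{-1}$, so that $\|Q\|\leq1/4$. The series
\[
 S(0,\zeta)\Pi=\Pi-4\sum_{k\geq0}\Pi(\zeta QU^*)^kQ\Pi
\]
converges uniformly in $h$ and $\zeta$. After truncating it, the left side of
\eqref{trace} becomes a finite combination of traces of words in $\Pi$, $Q$, $U$
and $U^*$, each beginning with $\Pi$. The mean over $\zeta$ retains exactly the
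words in which $U$ and $U^*$ occur equally often. The sum on the right of
\eqref{trace} is obtained from the same words by deleting $U$ and $U^*$. So we
must show that $U^{\pm1}$ can be moved past $\Pi$ and $Q$ at a cost of
$o(h^{-n})$ in the trace.

By \eqref{comm}, $\|[U,(1+D)^{-1}]\|\to0$. By the Stone--Weierstrass theorem,
$\|[U^{\pm1},g(D)]\|\to0$ for every continuous $g$ on $[0,\infty)$ that vanishes
at infinity. For any $\eps>0$, the operators $\Pi$ and $Q$ agree with such
functions of $D$, bounded by one, outside the spectral subspace for
$[4-\eps,4+\eps]$. By \eqref{weyl}, that subspace has dimension at most
$C\eps h^{-n}$ for small $h$. Letting $h\to0$ and then $\eps\to0$ proves
\eqref{trace}.

Fix $\tau>0$ and take $\varphi(s)=\frac12\log\max\{s,\tau^2\}\geq\frac12\log s$.
Since $\av{\log|a-\zeta|}=\log\max\{a,1\}$ for $a\geq0$, we get from
\eqref{trace} and \eqref{basic}
\[
 \av{L(\tau,\cdot)}-\log\det S(0,0)\geq\sum_j\log^+\frac1{d_j}-o(h^{-n}).
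\]
The sum equals $\nu^{-1}c(p)h^{-n}+o(h^{-n})$ by \eqref{upper}. Finally,
lemma~\ref{count} gives
\[
 \big\langle L(\tau,\cdot)-L(\sqrt h,\cdot)\big\rangle
 =\int_{\sqrt h}^\tau\av{\NN(t,\cdot)}\frac{dt}t\leq C\tau^2h^{-n}.
\]
As $\tau$ is arbitrary, the lemma follows. \fin

The next lemma bounds $S^{-1}$ by the Hessian of $\log\det S$ with respect to the
potential. This is where \eqref{sym} enters.

\begin{lemma} \label{hess}
There is a constant $C_0$, independent of $V_0$, with the following property. Let
$W$ range over a bounded subset of $C^\infty(M)$, with $\|W\|_\infty\leq1$. Let
$|\zeta|=1$ and $\det S(W,\zeta)\neq0$. Suppose that
\[
 \big|\partial_W^2\log\det S(W,\zeta)[q,q']\big|\leq\beta\|q\|\,\|q'\|,
 \qquad q,q'\in\EE(C_0/h).
\]
Then $\|S(W,\zeta)^{-1}\|\leq h^{-C}(1+\beta)^{1/2}$ for small $h$, uniformly in
$W$, $\zeta$ and $\beta$.
\end{lemma}

\Proof Put $R:=(B+W-r\zeta)^{-1}$ and
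\[
 \Gamma:=R-\tilde R=RK\tilde R=\tilde RKR.
\]
Then $\Gamma$ has rank at most $Ch^{-n}$. Let $\Gamma(x,y)$ be its kernel with
respect to $w\,dy$, and let $G$ be the norm of this kernel in $L^2(M\times M)$.
Direct multiplication shows that $S^{-1}=(1+4r\Pi RU)|\LL$. So it is enough to
prove $G\leq h^{-C}(1+\beta)^{1/2}$.

The first derivative of $\log\det S$ in the direction $q$ is $\Tr(q\Gamma)$.
Differentiating again,
\[
 \partial_W^2\log\det S[q,q']
 =-\Tr\big(q\Gamma q'\Gamma+q\Gamma q'\tilde R+q\tilde Rq'\Gamma\big).
\]
Let ${}^t$ denote transposition for the bilinear form in \eqref{sym}. Then
$R^t=R$, so $\Gamma-\Gamma^t=\tilde R^t-\tilde R$ has norm at most $C$. The trace
norm of $\Gamma$ is at most $h^{-C}G$, and unit vectors of $\EE(C_0/h)$ have
supremum norm at most $h^{-C}$. We may therefore replace the trace above by
$\Tr(q\Gamma q'\Gamma^t)$, with an error of at most $h^{-C}G$. For unit vectors
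$q,q'\in\EE(C_0/h)$ this gives
\begin{equation} \label{square}
 \Big|\iint q(x)q'(y)\,\Gamma(x,y)^2w(x)w(y)\,dx\,dy\Big|\leq\beta+h^{-C}G.
\end{equation}

We next show that these test functions capture almost all of $\Gamma(x,y)^2$. Call
an $h$-dependent family of functions \emph{localized} if its $L^2$ distance from
$\EE(\Lambda/h)$ is $O(h^\infty)$ for some fixed $\Lambda$. We use two standard
consequences of the semiclassical calculus, see \cite[chapter 14]{Zw} and
\cite[appendix E]{DZ}.
\begin{itemize}
\item[a)] Let $P$ be an elliptic differential operator of order $k$, with a fixed
principal symbol and coefficients bounded in $C^\infty$. If $|z|\leq16h^{-k}$,
$\|u\|\leq C$ and $(P-z)u$ is localized, then $u$ is localized.
\item[b)] The product of a fixed smooth function with one or two unit vectors of
$\EE(\Lambda/h)$ is localized.
\end{itemize}
In both cases the new value of $\Lambda$ depends only on the old one, on $M$ and
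on the principal symbol. Statement a) comes from the parametrix of $h^k(P-z)$ in
the region of large $|\xi|$.

Let $(\phi_j)$ be an orthonormal basis of $\LL$ consisting of eigenfunctions of
$B^*B$. The $U\phi_j$ are eigenfunctions of $BB^*$, and all these eigenvalues are
at most $16h^{-2m}$. The ranges of $K$ and $K^t$ are spanned by the $U\phi_j$ and
the $\bar\phi_j/w$ respectively. These functions are localized by a) and b). Now
\[
 (B+W-r\zeta)\Gamma=K\tilde R,\qquad(B+W-r\zeta)\Gamma^t=K^t\tilde R^t.
\]
By a), the images of unit vectors under $\Gamma/(1+G)$ and $\Gamma^t/(1+G)$ are
uniformly localized. Since the rank is at most $Ch^{-n}$, there is
$\Gamma_0\in\EE(\Lambda/h)\otimes\EE(\Lambda/h)$ with
\[
 \|\Gamma-\Gamma_0\|_{L^2(M\times M)}=O(h^\infty)(1+G),
\]
where $\Lambda$ is independent of $V_0$.

Put $g(x,y):=\Gamma_0(x,y)^2w(x)w(y)$. By b), we can fix $C_0$ so that $g$ lies
within $O(h^\infty)(1+G)^2$ of $\EE(C_0/h)\otimes\EE(C_0/h)$. Replacing $\Gamma$
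by $\Gamma_0$ in \eqref{square} causes an error of the same order. Letting $q$ and
$q'$ run through the basis vectors $e_j\in\EE(C_0/h)$, we conclude that
\[
 \|g\|\leq h^{-C}(\beta+G)+O(h^\infty)(1+G)^2.
\]
On the other hand, $\|\Gamma_0\|_{L^2}^2\leq C\|g\|_{L^1}\leq C\|g\|$. Hence
$G^2\leq h^{-C}(1+\beta+G)$, which gives the required bound. \fin

\Proofof{theorem~\ref{lift}} Let $E:=\EE(C_0/h)$, $k:=\dim E$ and
$\varrho:=e^{-\delta/h}$. Then $k\leq h^{-C}$, and the functions $W\in E$ with
$\|W\|\leq4\varrho$ are $O(h^\infty)$ in every $C^s$ norm. For these $W$ and for
$|\zeta|=1$ define
\[
 F(W,\zeta):=1+L(\sqrt h,\zeta)-\log|\det S(W,\zeta)|.
\]
This function is plurisuperharmonic in $W$. By \eqref{basic}, the singular values
of $S(W,\zeta)$ differ from the $\sigma_j(\zeta)$ by $O(h^\infty)$. So
$L(\sqrt h,\zeta)$ changes by less than one if it is computed from $S(W,\zeta)$.
Also, at most $\NN(2\sqrt h,\zeta)$ singular values of $S(W,\zeta)$ lie below
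$\sqrt h$. Hence
\begin{equation} \label{F}
 0\leq F(W,\zeta)\leq2+\NN(2\sqrt h,\zeta)\log^+\|S(W,\zeta)^{-1}\|.
\end{equation}
Subharmonicity in $\zeta$, together with \eqref{basic} and \eqref{upper}, gives
\[
 \av{\log|\det S(0,\cdot)|}\geq\log\det S(0,0)\geq-Ch^{-n}.
\]
Therefore
\begin{equation} \label{F0}
 \av{F(0,\cdot)}\leq Ch^{-n}.
\end{equation}

\underline{Step 1}: a complex potential for each $\zeta$. Fix $\zeta$ with
$F(0,\zeta)<\infty$; this excludes finitely many points. Put
$\kappa:=(1+F(0,\zeta))k^2/\varrho^2$. The lower semicontinuous function
\[
 W\longmapsto F(W,\zeta)+\kappa\|W\|^2
\]
attains its minimum over the ball $\|W\|\leq\varrho/k$ of $E$ at some $W_\zeta$.
On the boundary it is larger than its value at $0$. So $W_\zeta$ is an interior
point, and $\det S(W_\zeta,\zeta)\neq0$. The second derivative test gives
\[
 \re\partial_W^2\log\det S(W_\zeta,\zeta)[q,q]\leq2\kappa\|q\|^2,\qquad q\in E.
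\]
The Hessian is complex bilinear. Multiplying $q$ by a phase, we get the same
bound for its modulus. By polarization, lemma~\ref{hess} applies with
$\beta=2\kappa$. Since $\log(1+s)\leq(n+1)\log(1/h)+h^{n+1}s$ for $s\geq0$,
\[
 \log^+\|S(W_\zeta,\zeta)^{-1}\|\leq\frac\delta h+C\log\frac1h+h^{n+1}F(0,\zeta).
\]
Substituting in \eqref{F} and using $\NN\leq Ch^{-n}$, we find
\[
 F(W_\zeta,\zeta)\leq\Phi(\zeta):=2+\frac{2\delta}h\,\NN(2\sqrt h,\zeta)
 +ChF(0,\zeta).
\]
By lemma~\ref{count} and \eqref{F0}, $\av\Phi\leq C\delta h^{-n}$.

\underline{Step 2}: one complex potential for the whole circle. The ball
$\|W\|\leq\varrho$ lies inside the ball with centre $W_\zeta$ and radius
$(1+1/k)\varrho$. The ratio of their volumes is $(1+1/k)^{2k}\leq e^2$. As
$F(\cdot,\zeta)$ is non-negative and superharmonic, its mean over the smaller
ball is at most $e^2F(W_\zeta,\zeta)\leq e^2\Phi(\zeta)$. By Fubini's theorem
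there are real $W_1,W_2\in E$ such that
\[
 \|W_1+iW_2\|\leq\varrho,\qquad\av{F(W_1+iW_2,\cdot)}\leq C\delta h^{-n}.
\]

\underline{Step 3}: a real potential. The function
$u(z):=\av{F(W_1+zW_2,\cdot)}$ is non-negative and superharmonic for $|z|<3$.
Apply the minimum principle in the half disc $\{|z|<2,\ \im z>0\}$. It gives
$u(i)\geq\omega\min_{[-2,2]}u$, where $\omega>0$ is the harmonic measure of the
diameter at $i$. So there is $z\in[-2,2]$ such that $W:=W_1+zW_2$ satisfies
$\av{F(W,\cdot)}\leq C\delta h^{-n}$. This $W$ is real, and
$\|W\|\leq3\varrho$.

Since $\|W\|_\infty=O(h^\infty)$, the operator $B+W$ is invertible. By
\eqref{basic}, $\|S(0,0)^{-1}\|=O(r)$, and hence
$\log|\det S(W,0)|=\log\det S(0,0)+o(1)$. Now \eqref{jensen} and
lemma~\ref{szego} give
\[
 \nu^{-1}J_{V_0+W}(r)\geq\nu^{-1}c(p)h^{-n}-C\delta h^{-n}-o(h^{-n}),
\]
which proves the theorem. \fin

\section{The counting function of $A+V$} \label{s4}

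Let $X_0:=C^\infty(M;\R)$. For $a>0$ let $X_a$ be the real Hilbert space of
functions $V=\sum V_je_j$ with $\sum e^{2a\mu_j}V_j^2<\infty$. Its elements are
real analytic \cite{Se69}. For every $a\geq0$, $X_a$ is a complete metric space
in which $\EE$ is dense.

\begin{theorem} \label{main}
Let $A$ satisfy \eqref{sym}. There is a constant $C$ such that, for every
$a\geq0$ and all $V$ in a dense $G_\delta$ subset of $X_a$, the operator $A+V$ is
invertible and
\[
 l_-(V)\leq c_*(A),\qquad l_+(V)\geq c(p)-Ca.
\]
If \eqref{star} also holds, then $l_-(V)<l_+(V)$ for all these $V$, provided
$a$ is zero or sufficiently small.
\end{theorem}

For multiples of the Laplacian we obtain an exact alternative.

\begin{corollary} \label{cor}
Let $f$ be a nowhere vanishing analytic complex function on $M$ and let
$A=-f\Delta$. If $f/|f|$ is constant, then $N_V(r)\sim c(p)r^{n/2}$ for every
smooth $V$. Otherwise there are real analytic $V:M\to\R$, arbitrarily small in
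$C^\infty$, for which $N_V(r)/r^{n/2}$ has no limit.
\end{corollary}

In the first case $A+V$ is, up to a constant factor, a bounded perturbation of
$-|f|\Delta$. The latter is self-adjoint in $L^2(|f|^{-1}dx)$, so Keldysh's
theorem \cite[section V.11]{GK} applies. The second case follows from
theorem~\ref{main}. Taking $f=1+i\eps\phi$, with $\phi$ real, analytic and
non-constant, gives strongly elliptic counterexamples arbitrarily close to
$-\Delta$. For small $\eps$ they have $d\neq0$, so they belong to the class
considered in \cite{AM}.

\medskip

\Proofof{theorem~\ref{main}} Let $X'$ be the set of $V\in X_a$ for which $A+V$ is
invertible. It is open.

\underline{Step 1}: $X'$ is dense. By \eqref{sym} and ellipticity, the range of
$A+V$ is the annihilator of its kernel under the form $\int uvw\,dx$. In
particular the index is zero. Suppose that the kernel has a basis
$u_1,\ldots,u_k$, $k\geq1$. Choose $W\in\EE$ with $\int Wu_1^2w\,dx\neq0$. By
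Lyapunov--Schmidt reduction, the kernel of $A+V+\eps W$ is isomorphic to that of
a $k\times k$ matrix
\[
 \eps\Big(\int Wu_iu_jw\,dx\Big)_{i,j}+O(\eps^2).
\]
For small $\eps\neq0$ its dimension is less than $k$. After at most $k$ such
perturbations we reach $X'$.

\underline{Step 2}: two sequences of dense open sets. Let $C:=C_0C_1$, with the
constants of theorem~\ref{lift}. For $j\geq1$ put
\begin{align*}
 O_j^-&:=\{V\in X':J_V(r)<(c_*(A)+1/j)r^\nu\text{ for some }r>j\},\\
 O_j^+&:=\{V\in X':J_V(r)>(c(p)-Ca-1/j)r^\nu\text{ for some }r>j\}.
\end{align*}
The non-zero eigenvalues of the compact operator $(A+V)^{-1}$ depend continuously
on $V$. So $V\mapsto J_V(r)$ is continuous on $X'$, and both sets are open. The
set $O_j^-$ contains $\EE\cap X'$, so it is dense.

Let $V_0\in X'$. Choose $\delta>C_0a$ with $C_1\delta<Ca+1/j$, and let $W$ be
given by theorem~\ref{lift}. Then $V_0+W\in O_j^+$ for small $h$. If $a=0$, then
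$W\to0$ in $C^\infty$ as $h\to0$. If $a>0$, then
\[
 \|W\|_{X_a}\leq3e^{(C_0a-\delta)/h}\longrightarrow0.
\]
Hence $O_j^+$ is dense.

\underline{Step 3}: conclusion. By Baire's theorem, $\bigcap_j(O_j^-\cap O_j^+)$
is a dense $G_\delta$ set. Its elements satisfy the two inequalities by
\eqref{NJ}. Under \eqref{star}, proposition~\ref{p1} shows that $l_-<l_+$ as soon
as $Ca<c(p)-c_*(A)$. \fin

The argument also applies in the presence of a boundary. Let $\Omega\subset\R^n$
be a bounded domain with a real analytic defining function $\rho$. Thus $\rho$ is
analytic near $\bar\Omega$, $\Omega=\{\rho>0\}$, and $d\rho\neq0$ on
$\partial\Omega$.

\begin{theorem} \label{dir}
Let $f$ be analytic and nowhere zero near $\bar\Omega$, and suppose that $f/|f|$
is not constant on $\Omega$. Let $p=f(x)|\xi|^2$. For a residual set of strictly
positive $V\in C^\infty(\bar\Omega)$, the operator $f(-\Delta+V)$ with Dirichlet
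boundary conditions satisfies $l_-<c(p)\leq l_+$.
\end{theorem}

\Proof These operators are all invertible, and \eqref{sym} holds on their domain
with $w=1/f$. We work in $L^2(\Omega,|f|^{-1}dx)$, take $\EE$ to be the real
polynomials, and perturb $B=f(-\Delta+V_0)$ by $fW$ in place of $W$. The absence
of a boundary was used at the following three points.

\underline{Step 1}: the deformation. Take $Y=\rho\im(\nabla f/f)$. Then
$I(Y)>0$, and the flow of $Y$ fixes $\partial\Omega$. For $|t|<t_0$, with $t_0$
independent of $V\in\EE$, the $B_t$ are elliptic Dirichlet problems with the
common domain $H^2\cap H_0^1$. The leading term of \eqref{weyl} holds for them
\cite{Agm}, and section~\ref{s2} uses only this term. So proposition~\ref{p1}
remains true.

\underline{Step 2}: lemmas~\ref{count} and~\ref{szego}. The polar decomposition
is now explicit: $U=f/|f|$ and $|B|=|f|(-\Delta+V_0)$. Formula \eqref{weyl} for
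$|B|$ is in \cite[section 17.5]{Ho85}. The commutator $[D,U]$ is $h^2$ times a
first order differential operator, so $\|[D,U]u\|\leq Ch\|(1+D)u\|$. Integration
by parts gives
\[
 \re\big(Du,(1-\zeta U^*)u\big)\geq-Ch^2\|\nabla u\|\,\|u\|,
\]
which implies \eqref{garding}. The two lemmas use no other information about $D$
and $U$.

\underline{Step 3}: lemma~\ref{hess}. Replace $\EE(C_0/h)$ by the space $E$ of
polynomials of degree at most $h^{-s}$, with $s$ to be chosen. Its dimension is
at most a power of $1/h$. By Markov's inequality, each $C^k$ norm on $E$ is
bounded by a power of $1/h$ times the $L^2$ norm. The factors $f$ and $w$ cancel,
so \eqref{square} holds with $g:=\Gamma(x,y)^2$ in place of
$\Gamma(x,y)^2w(x)w(y)$.

The identity $\Gamma=\tilde RK\tilde R+\tilde RKRK\tilde R$ expresses the kernel
of $\Gamma$ as a combination of the products
$\tilde RU\phi_i\otimes\tilde R^t(\bar\phi_j/w)$. The coefficients are at most
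$h^{-C}(1+G)$. By elliptic regularity up to the boundary, each factor has $C^1$
norm at most $h^{-C}$. Hence $\|g\|_{C^1}\leq h^{-C}(1+G)^2$, with $C$
independent of $s$. By Jackson's theorem we can fix $s$ so that the distance from
$g$ to $E\otimes E$ is $o(1)(1+G)^2$. As before, $G^2\leq C\|g\|$ now gives
$G\leq h^{-C}(1+\beta)^{1/2}$.

With these changes the proof of theorem~\ref{lift} applies as written. Steps 2
and 3 of the proof of theorem~\ref{main}, with $a=0$, finish the argument in the
open set of strictly positive potentials. \fin

\section{Examples on the torus} \label{s5}

Let $M=(\R/2\pi\Z)^n$, and let $\omega_n$ be the volume of the unit ball of
$\R^n$. Here the deformation can be continued to infinity, which gives explicit
bounds.

\begin{proposition} \label{torus}
Let $\Theta$ be holomorphic near the closed unit disc, with no zeros in
$0<|z|\leq1$. Let $A=-\Theta(e^{ix_1})^{-1}\Delta$. Then, for all $V$ in a dense
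$G_\delta$ subset of $C^\infty(M;\R)$,
\[
 l_-(V)\leq\omega_n|\Theta(0)|^{n/2},\qquad
 l_+(V)\geq\omega_n\big\langle|\Theta|^{n/2}\big\rangle.
\]
\end{proposition}

\Proof The elements of $\EE$ are trigonometric polynomials. For $V\in\EE$,
translation in $x_1$ gives the family
\[
 B_t=-\Theta(e^{i(x_1+t)})^{-1}\Delta+V(x_1+t,x_2,\ldots,x_n).
\]
It is holomorphic and elliptic in a half plane $\im t>-\eps$, and
\[
 c(b_t)=\omega_n\big\langle|\Theta(e^{-\im t}\zeta)|^{n/2}\big\rangle.
\]
Letting $\im t\to\infty$ in lemma~\ref{deform}, we get
$c_*(A)\leq\omega_n|\Theta(0)|^{n/2}$. Now apply theorem~\ref{main} with $a=0$.
\fin

If $\re\Theta>0$ on the closed disc, then $A$ is strongly elliptic, and
$|d|=\omega_n|\Theta(0)|^{n/2}$ by the mean value property. For non-constant
$\Theta$ and generic $V$ we therefore have
\[
 l_-\leq|d|<c(p)\leq l_+.
\]
The inequalities of \cite{AM} confine a limit, when there is one, to the interval
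$[\,|d|,c(p)]$. Here a single operator oscillates across the whole interval.

Take $\Theta(z)=(1+bz)/(1-bz)$ with $0<b<1$. Then $\Theta(0)=1$, while
$\langle|\Theta|^{n/2}\rangle\to\infty$ as $b\to1$ if $n\geq2$. So in each
dimension $n\geq2$ the ratio $l_+/l_-$ is unbounded among scalar strongly
elliptic operators of second order.

Finally take $\Theta(z)=z$. For generic real $V$, the operator
$-e^{-ix_1}\Delta+V$ has discrete spectrum, and
\[
 l_-(V)=0,\qquad l_+(V)\geq\omega_n.
\]
The symbol in this last example meets every ray. We do not know whether
$l_-=0<l_+$ can occur when a ray is omitted.

\begin{thebibliography}{99}

\bibitem{Agm} S.~Agmon, On kernels, eigenvalues, and eigenfunctions of operators
related to elliptic problems, \emph{Comm. Pure Appl. Math.} 18 (1965).

\bibitem{Ag} M.S.~Agranovich, Elliptic operators on closed manifolds, in
\emph{Partial Differential Equations VI}, Encyclopaedia Math. Sci. 63, Springer,
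1994.

\bibitem{AM} M.S.~Agranovich and A.S.~Markus, On spectral properties of elliptic
pseudo-differential operators far from self-adjoint ones, \emph{Z. Anal.
Anwendungen} 8 (1989).

\bibitem{AC} J.~Aguilar and J.M.~Combes, A class of analytic perturbations for
one-body Schr\"odinger Hamiltonians, \emph{Comm. Math. Phys.} 22 (1971).

\bibitem{BM} W.~Bordeaux Montrieux, Loi de Weyl presque s\^ure pour un syst\`eme
diff\'erentiel en dimension 1, \emph{Ann. Henri Poincar\'e} 12 (2011).

\bibitem{BS} W.~Bordeaux Montrieux and J.~Sj\"ostrand, Almost sure Weyl
asymptotics for non-self-adjoint elliptic operators on compact manifolds,
\emph{Ann. Fac. Sci. Toulouse Math.} 19 (2010).

\bibitem{CH} T.~Christiansen and P.D.~Hislop, The resonance counting function for
Schr\"odinger operators with generic potentials, \emph{Math. Res. Lett.} 12
(2005); arXiv:math-ph/0505065.

\bibitem{DZ} S.~Dyatlov and M.~Zworski, \emph{Mathematical Theory of Scattering
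Resonances}, Amer. Math. Soc., 2019.

\bibitem{Ek} I.~Ekeland, On the variational principle, \emph{J. Math. Anal.
Appl.} 47 (1974).

\bibitem{GK} I.C.~Gohberg and M.G.~Krein, \emph{Introduction to the Theory of
Linear Nonselfadjoint Operators}, Amer. Math. Soc., 1969.

\bibitem{HS} M.~Hager and J.~Sj\"ostrand, Eigenvalue asymptotics for randomly
perturbed non-selfadjoint operators, \emph{Math. Ann.} 342 (2008);
arXiv:math/0601381.

\bibitem{Ho68} L.~H\"ormander, The spectral function of an elliptic operator,
\emph{Acta Math.} 121 (1968).

\bibitem{Ho85} L.~H\"ormander, \emph{The Analysis of Linear Partial Differential
Operators III}, Springer, 1985.

\bibitem{Ka} T.~Kato, \emph{Perturbation Theory for Linear Operators}, second
edition, Springer, 1976.

\bibitem{MS} A.~Melin and J.~Sj\"ostrand, Determinants of pseudodifferential
operators and complex deformations of phase space, \emph{Methods Appl. Anal.} 9
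(2002).

\bibitem{MN} C.B.~Morrey and L.~Nirenberg, On the analyticity of the solutions of
linear elliptic systems of partial differential equations, \emph{Comm. Pure Appl.
Math.} 10 (1957).

\bibitem{Se67} R.T.~Seeley, Complex powers of an elliptic operator, \emph{Proc.
Sympos. Pure Math.} 10, Amer. Math. Soc., 1967.

\bibitem{Se69} R.T.~Seeley, Eigenfunction expansions of analytic functions,
\emph{Proc. Amer. Math. Soc.} 21 (1969).

\bibitem{Se86} R.T.~Seeley, A simple example of spectral pathology for
differential operators, \emph{Comm. Partial Differential Equations} 11 (1986).

\bibitem{Sj} J.~Sj\"ostrand, Eigenvalue distribution for non-self-adjoint
operators with small multiplicative random perturbations, \emph{Ann. Fac. Sci.
Toulouse Math.} 18 (2009); arXiv:0802.3584.

\bibitem{Zw} M.~Zworski, \emph{Semiclassical Analysis}, Amer. Math. Soc., 2012.

\end{thebibliography}

\end{document}
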